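\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{de}{Definition}
\newtheorem*{nthm}{Theorem}
\newtheorem*{nprop}{Proposition}
\newtheorem*{nlem}{Lemma}
\newtheorem*{ncor}{Corollary}

\newcommand{\tpoint}[1]{\vspace{3mm}\par\noindent\refstepcounter{subsection}{\bf\thesubsection.} {\em #1.} }
\newcommand{\spoint}{\vspace{3mm}\par\noindent\refstepcounter{subsection}{\bf\thesubsection.} }
\numberwithin{equation}{section}

\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\sch}{sch}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\mult}{mult}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\GK}{\mathcal{G}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
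\newcommand{\cU}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\N}{\mathfrak{N}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\rv}{\rho^{\vee}}
\newcommand{\Lv}{\Lambda^{\vee}}

\begin{document}

\title[Whittaker functions and differential forms]{Whittaker Functions on $p$-adic Kac-Moody Groups and Differential Forms on the Dual Unipotent Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Casselman-Shalika formula for split Kac-Moody groups of arbitrary type over a non-archimedean local field. The factor in front of the Weyl-Kac character is identified with the supercharacter of an enveloping algebra, built from differential forms on the maximal unipotent subgroup of the dual group. A vanishing theorem then gives the sign of every exponent in this factor for a large class of indefinite types. In rank two this settles a conjecture of Muthiah, Pusk\'as and Whitehead.
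\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\spoint The formula of Casselman and Shalika \cite{cs} writes the unramified Whittaker function of a split $p$-adic group as a character of the dual group times a product over the positive roots. Patnaik \cite{pat} extended it to simply-laced untwisted affine Kac-Moody groups, where an extra factor, supported on the imaginary roots, appears. Patnaik and Pusk\'as \cite{pp} went on to treat symmetrizable Kac-Moody groups and their metaplectic covers. The same correction factor occurs in Macdonald's formula for the spherical function \cite{bgr}.

In affine type the factor is known from the constant term identity \cite{cher,mac}. In indefinite type the formula of \cite{pp} contains it as an unevaluated constant of proportionality. Muthiah, Pusk\'as and Whitehead \cite{mpw} wrote it as an infinite product and collected the exponents into polynomials $m_\gamma(t)$, one for each imaginary root $\gamma$. They gave an algorithm and an alternating sum for $m_\gamma(t)$, and showed that it is divisible by $(1-t)^2$. They asked for a Lie-theoretic meaning of the coefficients and for a bound on the degree, and they conjectured that in rank two hyperbolic type the coefficients of $m_\gamma(t)/(1-t)^2$ alternate in sign. The expansion of the factor in characters and its convergence were studied in \cite{llo} and \cite{chen}.

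In this paper we identify the factor in every type. Let $G$ be a split Kac-Moody group over a non-archimedean local field with $q$ elements in its residue field. Its generalized Cartan matrix is arbitrary, and we write $-n_{ij}$ for the off-diagonal entries. Let $R^+_{re}$ and $R^+_{im}$ be the sets of positive real and imaginary roots of the dual Lie algebra $\mathfrak g^\vee$. The maximal unipotent subgroup $\sU$ of the complex dual group is a union of finite-dimensional varieties, which are singular in general. We show that the cohomology of their Du Bois complexes stabilizes to a Hopf algebra. Its dual is the enveloping algebra of a Lie superalgebra
\[ \N=\bigoplus \N_\gamma^{p,r}, \]
graded by a weight $\gamma$, a form degree $p$ and a cohomological degree $r$. Each $\N_\gamma$ is finite-dimensional, and the part of $\N$ with $p=0$ is the negative nilpotent subalgebra of $\mathfrak g^\vee$.

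\begin{nthm}[see Theorem \ref{main}]
\emph{(1)} For every dominant coweight $\lambda$, the unramified Whittaker function of $G$ satisfies
\begin{equation}\label{cs-intro}
\W(\pi^\lambda)=q^{\la\rho,\lambda\ra}\prod_{\beta\in R^+_{re}}(1-q^{-1}e^{-\beta})\prod_{\gamma\in R^+_{im}}\ \prod_{p=1}^{\hgt\gamma}(1-q^{-p}e^{-\gamma})^{-m(\gamma,p)}\ \chi_\lambda ,
\end{equation}
where $\chi_\lambda$ is the Weyl-Kac character and
\[ m(\gamma,p)=\sum_r(-1)^{p+r}\dim\N_\gamma^{p,r}. \]

\emph{(2)} Suppose that
\begin{equation}\label{H}\tag{H}
n_{ij}\neq1\quad\text{and}\quad n_{ij}n_{ji}\neq4\qquad\text{for all } i\neq j.
\end{equation}
Then $\N^{p,r}=0$ for $r>0$, so that $(-1)^pm(\gamma,p)=\dim\N^{p,0}_\gamma\geq0$. The superalgebra $\N$ is generated by one even and one odd element for each simple root. For $\gamma\in R^+_{im}$, the polynomial $m_\gamma(t)=\sum_{p\geq0}m(\gamma,p)t^p$ satisfies
\[ m_\gamma(-t)\in(1+t)^2\,\Z_{\geq0}[t]. \]
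\end{nthm}

Equivalently, the two products in (\ref{cs-intro}) form the supercharacter of the enveloping algebra of the ideal $\N^{p>0}$. Our $m_\gamma(t)$ are the polynomials of \cite{mpw} (see \S\ref{mac}). Part (1) therefore interprets their coefficients and bounds their degrees. Under (\ref{H}), the proof of (2) realizes each coefficient of $m_\gamma(t)/(1-t)^2$, up to its sign, as the dimension of a vector space.

\begin{ncor}[see \S\ref{rank2}]
In rank two hyperbolic type, the polynomials $m_\gamma(t)/(1-t)^2$, $\gamma\in R^+_{im}$, all have alternating coefficients if and only if no entry of the Cartan matrix equals $-1$.
\end{ncor}

Here ``alternating'' allows zero coefficients, which do occur. Thus the conjecture of \cite{mpw} is true except for one family of matrices, for which it is false.

\spoint The reduction of $\W$ to a sum of Demazure-Lusztig operators follows the plan of \cite{pat,pp}, and the operators are those of Brubaker, Bump and Licata \cite{bbl}. We give the argument in full, since we do not assume symmetrizability and since we need the constant of proportionality in a particular form. The main new material is the construction of $\N$ and the vanishing theorem.

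Two earlier ideas lie behind the construction. In finite type, Iwahori-Whittaker functions are Euler characteristics of motivic Chern classes of Schubert cells \cite{amss,ms}. In affine type, Fishel, Grojnowski and Teleman \cite{fgt} explained the constant term identity by the Dolbeault cohomology of flag varieties of loop groups, and it was suggested in \cite{mpw} that Dolbeault cohomology should play a similar role in general. We work on the opposite big cell and not on the whole flag variety. Its group law provides a Hopf algebra, and this is what allows us to pass from the coefficients of a series to the exponents in its product expansion.

\section{Finite Dimensional Case}

\spoint Suppose that $G$ is reductive, and let $\n$ be the Lie algebra of $\sU$. The algebra of differential forms $\Omega^\bullet(\sU)=\C[\sU]\otimes\bigwedge\n^*$ is a Hopf superalgebra. Its graded dual is the enveloping algebra of $\N=\n\oplus\xi\n$, where $\xi$ is an odd variable. If $p$-forms are counted with the weight $(-t)^p$, its character is
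\[ \prod_{\beta>0}\frac{1-te^{-\beta}}{1-e^{-\beta}} . \]
At $t=q^{-1}$ the numerator is the product in the formula of \cite{cs}. The denominator is absorbed by the Weyl character formula.

\spoint The general proof has three steps.

\emph{Step 1} (\S\S\ref{sec-whit}--\ref{sec-alg}). The Whittaker function is the numerator of the Weyl-Kac formula times a series $\GK=\sum_{w}\GK_w$. Each $\GK_w$ is a sum over subexpressions of a reduced word for $w$.

\emph{Step 2} (\S\ref{sec-N}). The term $\GK_w$ is the Euler characteristic of the logarithmic forms vanishing along the boundary of an open part of a Bott-Samelson variety. These pieces assemble into the cohomology of $\sU$.

\emph{Step 3} (\S\ref{sec-van}). Under (\ref{H}), the pieces have no higher cohomology.

\section{Notations on Kac-Moody Algebras and Groups}

\tpoint{Root data}\label{roots} Let $\Lambda$ and $\Lv$ be dual lattices containing finite families of simple roots $a_i\in\Lambda$ and simple coroots $\alpha_i\in\Lv$. Both families are assumed linearly independent, and $(\la a_i,\alpha_j\ra)$ is a generalized Cartan matrix. Put $n_{ij}=-\la a_i,\alpha_j\ra$ for $i\neq j$. Let $W$ be the Weyl group, with simple reflections $s_i$ and length function $\ell$. Fix rational vectors $\rho,\rv$ with $\la\rho,\alpha_i\ra=\la a_i,\rv\ra=1$ for all $i$. Let $Q_+=\sum\Z_{\geq0}\alpha_i$, and write $\hgt\gamma=\la\rho,\gamma\ra$.

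The $\alpha_i$ are the simple roots of the complex Kac-Moody algebra $\mathfrak g^\vee$, which we define by the Serre relations, as in \cite{kum}. Let $\n$ be its negative nilpotent subalgebra. By \cite[Theorem 5.4]{kac}, $R^+_{im}$ consists of the $W$-translates of the nonzero $\gamma\in Q_+$ which have connected support and satisfy $\la a_i,\gamma\ra\leq0$ for all $i$. For $y\in W$ put
\[ S_y=\{\beta\in R^+_{re}\mid y^{-1}\beta<0\}. \]
This set has $\ell(y)$ elements, and their sum is $\rv-y\rv$.

For dominant $\lambda\in\Lv$, let $\chi_\lambda$ be the character of the maximal integrable $\mathfrak g^\vee$-module of highest weight $\lambda$. This module is irreducible in the symmetrizable case. The Weyl-Kac formula, extended to all types by Kumar and Mathieu \cite[\S8.3]{kum}, reads
\begin{equation}\label{wk}
\mathfrak D\,\chi_\lambda=\sum_{y\in W}(-1)^{\ell(y)}e^{y(\lambda+\rv)-\rv},\qquad \mathfrak D=\prod_{\gamma>0}(1-e^{-\gamma})^{\mult\gamma}.
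\end{equation}

\tpoint{Series} Let $\Q$ be the ring of formal power series in the $e^{-\alpha_i}$ over $\Z[t]$. Let $\Q_{\geq h}$ be the ideal of series involving only $e^{-\gamma}$ with $\hgt\gamma\geq h$. A rational function whose denominator is a product of terms $1-e^{\pm\beta}$, $\beta\in R^+_{re}$, is always expanded in powers of the $e^{-\beta}$.

Let $V=\bigoplus V^{p,r}_\gamma$ be graded by $\gamma\in Q_+$ and $p,r\geq0$, with each $V_\gamma$ finite-dimensional. We give $V^{p,r}$ the parity of $p+r$, and set
\[ \sch V=\sum(-1)^{p+r}\dim V^{p,r}_\gamma\ t^pe^{-\gamma}\in\Q. \]
The dual of $V^{p,r}_\gamma$ is labelled by the same three indices.

\tpoint{Recollections on $p$-adic Kac-Moody groups}\label{padic} Let $\K$ be a non-archimedean local field with valuation $v$, ring of integers $\O$, uniformizer $\pi$ and residue field of size $q$. Give $\O$ volume $1$. Let $G$ be the minimal split Kac-Moody group over $\K$ attached to the root datum. It has a torus $A$, unipotent subgroups $U$ and $U^-$, and a root subgroup $x_b(\K)$ for each real root $b$. The product map $U^-\times A\times U\to G$ is injective.

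For a simple root $a=a_i$ we have $U=x_a(\K)\ltimes U^a$ and $U^-=x_{-a}(\K)\ltimes U^{-,a}$, where $U^a$ and $U^{-,a}$ are normalized by $A$ and by $x_{\pm a}(\K)$. We choose signs and the lift $\dot s_i$ so that the following identity of $SL_2$ holds:
\begin{equation}\label{sl2}
x_a(c)\,\dot s_i=x_{-a}(c^{-1})\,c^{\alpha_i}\,x_a(-c^{-1})\qquad(c\in\K^*).
\end{equation}

Let $K$ and $I^-\subset K$ be the fixators of the origin and of the negative fundamental alcove in the masure of $G$. They are the analogues of the maximal compact subgroup and of the opposite Iwahori subgroup. The group $K$ contains $A_\O$ and all $x_b(\O)$, and hence a lift $\dot w$ of each $w\in W$. Put $U^-_\O=U^-\cap K$ and $\X=U^-_\O\backslash U^-$. We use three known facts.

\begin{enumerate}
\item[(F1)] $I^-=U^-_\O\,A_\O\,(U\cap I^-)$, and $x_b(\pi\O)\subset I^-$ for every real root $b$.
\item[(F2)] $G=\bigsqcup_{\mu\in\Lv}K\pi^\mu U=\bigsqcup_{w\in W,\,\mu\in\Lv}I^-\dot w\pi^\mu U$.
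\item[(F3)] The subset $\X(\mu)=U^-_\O\backslash(U^-\cap K\pi^\mu U)$ of $\X$ is finite, and it is empty unless $\mu\in-Q_+$.
\end{enumerate}
For (F1) and (F2) see \cite{gr,rou}, or the exposition \cite{heb2}. The statement (F3) is H\'ebert's Gindikin-Karpelevich finiteness theorem \cite{heb}. In untwisted affine type it was first proved in \cite{bgkp}.

\section{Whittaker Sums and the Recursion Formula}\label{sec-whit}

\spoint Let $\psi$ be a principal unramified character of $U^-$. Thus $\psi(u)=\prod_i\psi_i(c_i(u))$, where $x_{-a_i}(c_i(u))$ is the projection of $u$ to $x_{-a_i}(\K)$, and $\psi_i$ is a character of $\K$ which is trivial on $\O$ but not on $\pi^{-1}\O$. For dominant $\lambda$ put $\psi_\lambda(u)=\psi(\pi^{-\lambda}u\pi^\lambda)$.

The character $\psi_\lambda$ is trivial on $U^-_\O$, because $c_i(U^-_\O)\subset\O$. To check this inclusion, suppose that $u'x_{-a}(c)\in K$ with $a=a_i$, $u'\in U^{-,a}$ and $v(c)<0$. By (\ref{sl2}) we have $x_{-a}(c)=k\,x_a(c)\,c^{\alpha_i}$ with $k=x_a(c^{-1})\dot s_i\in K$. Then $k^{-1}u'k$ lies in $U^-\cap K\pi^{-v(c)\alpha_i}U$, contrary to (F3).

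For $w\in W$, let $\Phi_w$ be the function on $G$ which equals $q^{\la\rho,\mu\ra}e^\mu$ on $I^-\dot w\pi^\mu U$ for each $\mu$, and which vanishes elsewhere. Consider a function $f$ on $\X$ whose values are arbitrary formal sums $\sum_\mu f_\mu e^\mu$. We call $f$ \emph{summable} if each $f_\mu$ is absolutely summable over $\X$, and we then put
\[ \Av_\lambda(f)=\sum_{u\in\X}\psi_\lambda(u)f(u). \]
By (F3), each $\Phi_w$ is summable, and so is $\sum_w\Phi_w$. The following is the definition of \cite[\S4]{pat}, in the form given in the remarks which follow it there.

\begin{de}
For dominant $\lambda$, the Iwahori-Whittaker sums and the value of the Whittaker function at $\pi^\lambda$ are
\[ \W_{w,\lambda}=q^{\la\rho,\lambda\ra}e^\lambda\Av_\lambda(\Phi_w),\qquad \W(\pi^\lambda)=\sum_{w\in W}\W_{w,\lambda}. \]
\end{de}

These values determine a function on $G$ through the rule $\W(kgu)=\psi(u)\W(g)$ for $k\in K$ and $u\in U^-$. It vanishes at $\pi^\lambda$ if $\lambda$ is not dominant.

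\spoint\label{recur} The next recursion is that of \cite[\S5]{pat}. It is proved there by commuting an intertwining integral with the average. We truncate the integral, so that every interchange takes place in an absolutely convergent sum.

\begin{nprop}
Let $s=s_i$ and $\alpha=\alpha_i$, and suppose that $\ell(ws)>\ell(w)$. Then, with $t=q^{-1}$ and with $s$ applied termwise,
\[ (1-e^{\alpha})\,\W_{ws,\lambda}=(1-te^{-\alpha})\,\W_{w,\lambda}^{\,s}-(1-t)\,\W_{w,\lambda}. \]
\end{nprop}

\begin{proof}
Put $a=a_i$ and $J(g)=\int_\K\Phi_w(g\,x_a(c)\dot s)\,dc$.

We first compute $J$. For $y\in W$, let $\eta=1$ if $ya>0$ and $\eta=0$ otherwise. By (F1) and (\ref{sl2}), the element $\dot y\,x_a(c)\dot s$ lies in $I^-\dot y\dot s$ if $v(c)\geq\eta$, and in $I^-\dot y\,\pi^{v(c)\alpha}U$ if $v(c)<\eta$. For $g\in I^-\dot y\pi^\mu U$, the decomposition $U=x_a(\K)\ltimes U^a$ and an affine change of the variable $c$ give $J(g)=q^{\la\rho,\mu\ra}e^{s\mu}J(\dot y)$. In particular, each coefficient of the integrand is nonnegative, locally constant and compactly supported. We find
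\begin{equation}\label{J}
(1-e^{-\alpha})J=(1-t)\,\Phi_w^s+(1-e^{-\alpha})\,\Phi^s_{ws}.
\end{equation}
So $(1-e^{-\alpha})J$ is summable.

Let $m=\la a,\lambda\ra$. Write $J=J'+J''$, where $J'$ is the integral over $v(c)\leq m+1$. By (\ref{sl2}),
\[ J'(u)=\sum_{k\leq m+1}e^{k\alpha}\int_{\O^*}\Phi_w\big(u\,x_{-a}(\pi^{-k}z)\big)\,dz . \]
Right translation by $x_{-a}(\K)$ permutes $\X$. By (F3), only finitely many $k$ contribute to a given coefficient of $J'$ on $\X$. Hence $J'$ is summable, and Fubini's theorem gives
\[ \Av_\lambda(J')=\sum_{k\leq m+1}e^{k\alpha}\int_{\O^*}\psi_i(-\pi^{m-k}z)\,dz\ \cdot\Av_\lambda(\Phi_w). \]
The last integral is $1-t$ for $k\leq m$ and $-t$ for $k=m+1$. Therefore
\begin{equation}\label{J1}
(1-e^{-\alpha})\Av_\lambda(J')=e^{m\alpha}(1-te^{\alpha})\Av_\lambda(\Phi_w).
\end{equation}

The function $(1-e^{-\alpha})J''$ is a difference of summable functions, so it is summable. If $v(b)\geq-m-1$ and $v(c)\geq m+2$, then
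\[ x_{-a}(b)\,x_a(c)\,\dot s\in x_a\big(c/(1+bc)\big)\,\dot s\,A_\O U, \]
and $c\mapsto c/(1+bc)$ is a measure-preserving bijection of $\pi^{m+2}\O$. So $J''$ is right invariant under $x_{-a}(\pi^{-m-1}\O)$. As $\psi_\lambda$ is nontrivial on this group, $\Av_\lambda((1-e^{-\alpha})J'')=0$.

The average of (\ref{J}) is thus equal to (\ref{J1}). Apply $s$ to this equality and multiply by $q^{\la\rho,\lambda\ra}e^\lambda$.
\end{proof}

\section{Algebraic Identities}\label{sec-alg}

\tpoint{Demazure-Lusztig operators} For a real root $\beta$ of $\mathfrak g^\vee$, of either sign, put
\[ \bb(\beta)=\frac{(1-t)e^{-\beta}}{1-e^{-\beta}},\qquad \bg(\beta)=\frac{1-te^{-\beta}}{1-e^{-\beta}},\qquad \bc(\beta)=-e^{-\beta}\bg(\beta). \]
Both $\bb(\beta)$ and $\bg(\beta)$ lie in $\Q$, and $\bb(\beta)\in e^{-\beta}\Q$ when $\beta>0$.

In the twisted group algebra of $W$ over the field of rational functions, set
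\[ T_i=\bc(\alpha_i)[s_i]+\bb(\alpha_i)[1]. \]
These operators preserve $\Z[t][\Lv]$. They satisfy the braid relations, which involve only finite root systems of rank two; see \cite{bbl} and \cite[\S6]{pat}. So $T_w$ is defined for every $w\in W$.

By (F1) and the injectivity of $U^-\times A\times U\to G$, the function $\Phi_1$ is supported on the trivial coset of $\X$. Hence $\W_{1,\lambda}=q^{\la\rho,\lambda\ra}e^\lambda$. Multiplication by $1-e^{\alpha_i}$ is injective on series supported in a translate of $-Q_+$. So Proposition \ref{recur} gives, by induction on $\ell(w)$,
\begin{equation}\label{W=T}
\W_{w,\lambda}=q^{\la\rho,\lambda\ra}\,T_{w^{-1}}(e^\lambda)\big|_{t=q^{-1}} .
\end{equation}

\tpoint{Subexpressions}\label{subex} Fix a reduced word $(i_1,\dots,i_n)$ for each $w\in W$. A \emph{subexpression} is a sequence $\sigma=(\sigma_0,\dots,\sigma_n)$ in $W$ with $\sigma_0=1$ and $\sigma_k\in\{\sigma_{k-1},\sigma_{k-1}s_{i_k}\}$. Call $k$ a \emph{fold} if $\sigma_k=\sigma_{k-1}$, and a \emph{crossing} otherwise. Put $\beta_k=\sigma_k\alpha_{i_k}$. Multiplying out $T_{i_1}\cdots T_{i_n}$ gives $T_w=\sum_yC_{w,y}[y]$ with
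\begin{equation}\label{Cwy}
C_{w,y}=\sum_{\sigma:\ \sigma_n=y}\ \prod_{\text{folds}}\bb(\beta_k)\prod_{\text{crossings}}\bc(-\beta_k).
\end{equation}
At a crossing, $S_{\sigma_k}$ is obtained from $S_{\sigma_{k-1}}$ by adding $-\beta_k$ or by removing $\beta_k$. This has the following consequence.
\begin{itemize}
\item[($*$)] The roots $\beta_k$ at the crossings consist of the elements of $-S_{\sigma_n}$, each taken once, together with pairs of opposite roots.
\end{itemize}

The next estimate controls all the infinite sums below. It is a combinatorial counterpart of a bound on lengths used in \cite{bgkp}.

\begin{nlem}
Let $\gamma(\sigma)$ be the sum of the positive roots $\beta_k$ which occur at folds. Then $\ell(w\sigma_n^{-1})\leq2\hgt\gamma(\sigma)$.
\end{nlem}

\begin{proof}
Put $x_k=s_{i_1}\cdots s_{i_k}\sigma_k^{-1}$. At a crossing, $x_k=x_{k-1}$. At a fold, $x_k=x_{k-1}s_{\beta_k}$, and $x_{k-1}\beta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$ is positive. If $\beta_k<0$, then $x_{k-1}$ makes the positive root $-\beta_k$ negative, so $\ell(x_k)<\ell(x_{k-1})$. If $\beta_k>0$, the length grows by at most $\ell(s_{\beta_k})$. Finally $\ell(s_\beta)\leq2\hgt\beta-1$ for $\beta\in R^+_{re}$, since the height of a non-simple $\beta$ can be lowered by a simple reflection.
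\end{proof}

\tpoint{The series $\GK$}\label{sym} By (\ref{Cwy}), ($*$) and Lemma \ref{subex},
\begin{equation}\label{depth}
e^{\rv-y\rv}C_{w,y}\in\Q_{\geq\ell(wy^{-1})/2}.
\end{equation}
So $C_y=\sum_wC_{w,y}$ converges in $e^{y\rv-\rv}\Q$. Put $\GK_w=C_{w,1}$ and $\GK=C_1=\sum_w\GK_w$. The constant term of $\GK$ is $1$. Since $\bc(\beta)\bc(-\beta)=\bg(\beta)\bg(-\beta)$, we obtain from ($*$)
\begin{equation}\label{Gw}
\GK_w=\sum_{\sigma:\ \sigma_n=1}\ \prod_{\text{folds}}\bb(\beta_k)\prod_{\text{crossings}}\bg(\beta_k).
\end{equation}

\begin{nprop}
For dominant $\lambda$ we have $\W(\pi^\lambda)=q^{\la\rho,\lambda\ra}\,\GK|_{t=q^{-1}}\,\mathfrak D\,\chi_\lambda$.
\end{nprop}

\begin{proof}
We have $1+T_i=\bg(\alpha_i)(1-e^{-\alpha_i}[s_i])$. If $\ell(ws_i)>\ell(w)$, then $T_w+T_{ws_i}$ is therefore a left multiple of $1-e^{-\alpha_i}[s_i]$. Any such multiple $\sum X_y[y]$ satisfies $X_{ys_i}=-e^{-y\alpha_i}X_y$. Summing over $w$ gives $C_{ys_i}=-e^{-y\alpha_i}C_y$, and so
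\begin{equation}\label{Cy}
C_y=(-1)^{\ell(y)}e^{y\rv-\rv}\,\GK .
\end{equation}
By (\ref{depth}), $C_{w,y}e^{y\lambda}$ lies in $e^\lambda\Q_{\geq\ell(y)+\ell(wy^{-1})/2}$. Each coefficient of $\sum_{w,y}C_{w,y}e^{y\lambda}$ is thus a finite sum of polynomials in $t$. We may rearrange the sum and specialize $t$, and the result follows from (\ref{W=T}), (\ref{Cy}) and (\ref{wk}).
\end{proof}

\tpoint{Comparison with Macdonald's correction factor}\label{mac} There are unique integers $m(\gamma,p)$ such that
\begin{equation}\label{prod}
\GK=\prod_{\gamma\in Q_+\setminus0}\ \prod_{p\geq0}(1-t^pe^{-\gamma})^{-m(\gamma,p)},
\end{equation}
and each $m_\gamma(t)=\sum_pm(\gamma,p)t^p$ is a polynomial. We take this as the definition of $m(\gamma,p)$; the formula in the introduction is proved in \S\ref{sec-pf}. In the symmetrizable case, the next lemma is the equality of the Whittaker and spherical correction factors found in \cite{pp}.

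\begin{nlem}
In the ring of power series in $t$ and the $e^{-\alpha_i}$, we have
\begin{equation}\label{macid}
\GK\cdot\Xi=\sum_{w\in W}t^{\ell(w)},\qquad\text{where}\quad \Xi=\sum_{y\in W}\prod_{\beta\in S_y}\frac{t-e^{-\beta}}{1-te^{-\beta}} .
\end{equation}
\end{nlem}

\begin{proof}
We have $\bb(\beta)+\bg(-\beta)=t$. So the sum of the products in (\ref{Gw}) over \emph{all} subexpressions is $t^{\ell(w)}$. The ratio $\bg(-\beta)/\bc(\beta)=(1-te^\beta)/(1-te^{-\beta})$ is inverted when $\beta$ changes sign. Comparing with (\ref{Cwy}) and using ($*$), we get
\[ t^{\ell(w)}=\sum_y(-1)^{\ell(y)}e^{\rv-y\rv}C_{w,y}\prod_{\beta\in S_y}\frac{t-e^{-\beta}}{1-te^{-\beta}} . \]
The term indexed by $(w,y)$ has total order at least $\ell(y)+\ell(wy^{-1})/2$. Sum over $w$ and use (\ref{Cy}).
\end{proof}

After the substitution $e^{-\beta}\mapsto e^\beta$, the identity (\ref{macid}) is the one which determines the series $\mathfrak m\,\Delta_{t,\mathrm{re}}/\Delta_{\mathrm{re}}$ in \cite[\S3]{mpw}. So our $m_\gamma(t)$ are the polynomials of that paper, for the root system of $\mathfrak g^\vee$.

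\spoint\label{support} Parts (1) and (2) of the following lemma are due to \cite{mpw}. We include a proof to make clear that no invariant form is needed.

\begin{nlem}
\begin{enumerate}
\item $\GK|_{t=0}=\mathfrak D^{-1}$.
\item $m_\gamma=1-t$ for $\gamma\in R^+_{re}$, and $m_\gamma=0$ if $\gamma$ is not a root.
\item $\deg m_\gamma\leq\hgt\gamma$.
\end{enumerate}
\end{nlem}

\begin{proof}
(1) Put $t=0$ in (\ref{macid}) and $\lambda=0$ in (\ref{wk}).

(2) Fix $i$. The monoid $M=Q_+\cap s_iQ_+$ meets each coset of $\Z\alpha_i$ in a finite set. Let $\Xi'$ be the part of $\Xi$ indexed by the $y$ with $\ell(s_iy)>\ell(y)$. For these $y$ we have $S_y\subset M$ and $S_{s_iy}=\{\alpha_i\}\cup s_iS_y$. With $f=(1-te^{-\alpha_i})\Xi'$, this gives
\[ \bg(\alpha_i)\,\Xi=\frac{f-e^{-\alpha_i}f^{s_i}}{1-e^{-\alpha_i}} . \]
The right side is $s_i$-invariant, as one sees on each coset of $\Z\alpha_i$. So $\bg(\alpha_i)\GK^{-1}$ is $s_i$-invariant, and hence supported in $-M$. By the uniqueness of product expansions, $m_{\alpha_i}=1-t$; for $\gamma\neq\alpha_i$ we get $m_\gamma=m_{s_i\gamma}$ if $\gamma\in M$, and $m_\gamma=0$ otherwise.

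This settles the real roots. If $m_\gamma\neq0$ and $\gamma$ is not a real root, it also shows that $W\gamma\subset Q_+$. We may then assume that $\gamma$ has minimal height in its orbit, so that $\la a_i,\gamma\ra\leq0$ for all $i$.

It remains to see that the support $J$ of $\gamma$ is connected. Set $e^{-\alpha_i}=0$ for $i\notin J$. Write $y=y_Jy'$ with $y_J$ in the parabolic subgroup $W_J$ and $y'$ minimal in $W_Jy$. The term of $\Xi$ indexed by $y$ becomes $t^{\ell(y')}$ times the term indexed by $y_J$. So by (\ref{macid}), $\GK$ becomes the corresponding series for the submatrix indexed by $J$. That series is the product of the series of the connected components of $J$. As $m_\gamma\neq0$, there is only one component.

(3) Fix $\gamma$ and take all $\la a_i,\lambda\ra$ large. Then $\psi_\lambda=1$ on the finite set $\X(-\gamma)$, and only $y=1$ in (\ref{wk}) contributes to the coefficient of $e^{\lambda-\gamma}$ in Proposition \ref{sym}. So the coefficient $P(t)\in\Z[t]$ of $e^{-\gamma}$ in $\GK$ satisfies
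\[ q^{\hgt\gamma}P(q^{-1})=|\X(-\gamma)|\in\Z \]
for every prime power $q$. This forces $\deg P\leq\hgt\gamma$. The monomials $t^pe^{-\gamma}$ with $p\leq\hgt\gamma$ are closed under multiplication, so only they occur in (\ref{prod}).
\end{proof}

\section{The Lie Superalgebra $\N$}\label{sec-N}

\tpoint{Forms on singular varieties}\label{dubois} For a complex variety $X$, possibly reducible, put
\[ \sH^{p,r}(X)=H^r_{\mathrm h}(X,\Omega^p_{\mathrm h}),\qquad \sH(X)=\bigoplus_{p,r}\sH^{p,r}(X). \]
Here $\Omega^p_{\mathrm h}$ is the sheaf of $p$-forms for the h-topology. By \cite{hj}, $\sH^{p,r}(X)$ is also the hypercohomology of the $p$-th Du Bois complex of $X$. We use the following standard properties.

\begin{enumerate}
\item[(D1)] $\sH$ is a contravariant functor to bigraded algebras which are supercommutative for the parity $p+r$. It carries a natural odd derivation $d$ of bidegree $(1,0)$. For smooth $X$ we have $\sH^{p,r}(X)=H^r(X,\Omega^p_X)$.
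\item[(D2)] The natural map $\sH(X)\otimes\sH(X')\to\sH(X\times X')$ is an isomorphism.
\item[(D3)] Let $Y\subset X$ be closed, and let $f:Z\to X$ be proper and an isomorphism over $X\setminus Y$. Suppose that $Z$ is smooth and that $D=f^{-1}(Y)_{\mathrm{red}}$ is a simple normal crossing divisor. Put $\E^p=\Omega^p_Z(\log D)(-D)$. There is a natural long exact sequence
\[ \cdots\to H^r(Z,\E^p)\to\sH^{p,r}(X)\to\sH^{p,r}(Y)\to H^{r+1}(Z,\E^p)\to\cdots, \]
and the first map followed by $f^*$ is induced by the inclusion $\E^p\subset\Omega^p_Z$.
\end{enumerate}
For (D1) see \cite{hj}, and for (D3) see \cite{st} and \cite[\S7.3]{ps}. Property (D2) follows from the K\"unneth formula for coherent sheaves, applied to the product of two smooth proper hypercoverings.

If a torus $\sT$ acts on $X$, then (D2) gives an algebra homomorphism $\sH(X)\to\Omega^\bullet(\sT)\otimes\sH(X)$. Its component in $\Omega^0(\sT)\otimes\sH(X)$ decomposes $\sH(X)$ into weight spaces. Our convention is that a function $\phi$ has weight $\gamma$ if $\phi(\tau x)=\gamma(\tau)^{-1}\phi(x)$.

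Evaluating the component in $\Omega^1(\sT)\otimes\sH(X)$ on a vector $h\in\operatorname{Lie}\sT$ gives an odd derivation $\iota_h$ of bidegree $(-1,0)$. It commutes with pullback along equivariant maps. On the forms on a smooth variety, it is contraction with the vector field generated by $h$.

\tpoint{The dual unipotent group}\label{dualU} We recall some facts from \cite[Chapter 7]{kum}. Let $\mathsf G$ be the simply connected complex Kac-Moody group with the Cartan matrix of $\mathfrak g^\vee$. Let $\sT\subset\sB\subset\sP_i$ be its maximal torus, Borel subgroup and minimal parabolic subgroups. The flag variety $\mathsf G/\sB$ is the union of the projective Schubert varieties $X_w$. For a weight $\nu$, let $\cL(\nu)$ be the line bundle induced from the character $-\nu$ of $\sB$. On each $X_w$ it is globally generated if $\nu$ is dominant, and ample if $\nu$ is also regular. Let $\omega_i$ be fundamental weights.

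Let $\sU$ be the group generated by the root subgroups of the negative real roots. We identify it with its open orbit $\sU\sB/\sB$. This orbit is the non-vanishing locus of the highest weight coordinate, a section of $\cL(\nu)$ for $\nu$ regular dominant, and every $\cL(\nu)$ is trivial on it. So
\[ \sU_n=\sU\cap\bigcup_{\ell(w)\leq n}X_w \]
is an affine variety, on which $\sT$ acts by conjugation.

The coordinate ring of $\sU_n$ is generated by the matrix coefficients $u\mapsto\la\xi,uv_\nu\ra$, where $v_\nu$ is the highest vector of an integrable module. These functions come from the graded dual of the enveloping algebra $\cU(\n)$, and they exhaust that dual as $\nu$ grows. Multiplication defines $\sT$-equivariant morphisms $\sU_m\times\sU_n\to\sU_{m+n}$; see \cite[\S7.3]{kum}.

\tpoint{Bott-Samelson varieties}\label{BS} For the reduced word $(i_1,\dots,i_n)$ of $w$, let
\[ Z=\sP_{i_1}\times^\sB\cdots\times^\sB\sP_{i_n}/\sB,\qquad \theta_k[g_1,\dots,g_n]=g_1\cdots g_k\sB,\qquad\theta=\theta_n . \]
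The variety $Z$ is a tower of $\mathbb P^1$-bundles. The divisors $D_k=\{g_k\in\sB\}$ form a simple normal crossing divisor $D$. The map $\theta$ sends $Z\setminus D$ isomorphically onto the open cell of $X_w$, and it sends $D$ to the boundary. Put
\[ Z_w^\circ=Z^\circ=\theta^{-1}(\sU),\qquad\E^p=\Omega^p_Z(\log D)(-D),\qquad\sE_w=\bigoplus_{p,r}H^r(Z^\circ,\E^p). \]

Each subexpression $\sigma$ defines a chart $Z_\sigma\cong\mathbb A^n$, in which $g_k=x_{-\alpha_{i_k}}(z_k)$ at a fold and $g_k=\dot s_{i_k}x_{-\alpha_{i_k}}(z_k)$ at a crossing. These charts are $\sT$-stable and cover $Z$. The coordinate $z_k$ has weight $\beta_k$, and $D\cap Z_\sigma$ is defined by the product of the $z_k$ over the folds. So $\E^\bullet$ is free on $Z_\sigma$, with basis the products of one element from each of the sets
\begin{equation}\label{basis}
\{z_k,dz_k\}\quad(k\text{ a fold}),\qquad\{1,dz_k\}\quad(k\text{ a crossing}).
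\end{equation}

\begin{nprop}
The weight spaces of $\sE_w$ are finite-dimensional. Every weight $\gamma$ of $\sE_w$ lies in $Q_+$ and satisfies $2\hgt\gamma\geq\ell(w)$. Moreover $\sch\sE_w=\GK_w$.
\end{nprop}

\begin{proof}
We use local cohomology along cells, in the manner of Kempf \cite{kempf}. Let $\tau\in\C^*$ act through a cocharacter of $\sT$ on which each simple root takes the value $-1$. It multiplies $z_k$ by $\tau^{\hgt\beta_k}$. The set of points which tend to the origin of $Z_\sigma$ as $\tau\to0$ is
\[ Y_\sigma=\{z\in Z_\sigma\mid z_k=0\text{ whenever }\beta_k<0\}. \]
Since $Z$ is projective, the cells $Y_\sigma$ are the successive differences of a filtration of $Z$ by closed subsets \cite{bb}. The points of $\sU y\sB/\sB$ tend to $y\sB$. So by the Birkhoff decomposition, $Z^\circ$ is the union of the $Y_\sigma$ with $\sigma_n=1$.

By excision and the long exact sequences of local cohomology, it suffices to prove the three assertions for
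\[ \bigoplus_{\sigma_n=1}H^\bullet_{Y_\sigma}(Z_\sigma,\E^\bullet). \]
The summand indexed by $\sigma$ is concentrated in the degree $\#\{k\mid\beta_k<0\}$. A basis is obtained by multiplying the basis (\ref{basis}) by the monomials $\prod z_k^{e_k}$ with $e_k\geq0$ for $\beta_k>0$ and $e_k<0$ for $\beta_k<0$.

The summand is thus a tensor product over $k$. The weights of the $k$-th factor are nonnegative multiples of the positive one of the roots $\pm\beta_k$. They are positive multiples if $k$ is a fold and $\beta_k>0$. So the weight spaces are finite-dimensional, all weights lie in $\gamma(\sigma)+Q_+$, and Lemma \ref{subex} gives the bound on heights.

For either sign of $\beta_k$, the supercharacter of the $k$-th factor is $\bb(\beta_k)$ at a fold and $\bg(\beta_k)$ at a crossing. Now use (\ref{Gw}).
\end{proof}

\tpoint{Definition of $\N$}\label{defN} Apply (D3) to the map $\bigsqcup_{\ell(w)=n}Z^\circ_w\to\sU_n$ and the closed subset $\sU_{n-1}$. We obtain a $\sT$-equivariant long exact sequence
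\begin{equation}\label{les}
\cdots\to\bigoplus_{\ell(w)=n}\sE_w^{p,r}\to\sH^{p,r}(\sU_n)\to\sH^{p,r}(\sU_{n-1})\to\bigoplus_{\ell(w)=n}\sE_w^{p,r+1}\to\cdots .
\end{equation}
By Proposition \ref{BS}, the weights of $\sH(\sU_n)$ lie in $Q_+$ and have finite multiplicity. Also, the space $\sH(\sU_n)_\gamma$ is independent of $n$ for $n\geq2\hgt\gamma$. Call this stable space $\A_\gamma$, and put $\A=\bigoplus_\gamma\A_\gamma$. Then $\A_0=\C$ and $\sch\A=\GK$.

The space $\A$ is a supercommutative algebra. Pullback along $\sU_n\times\sU_n\to\sU_{2n}$, for large $n$, gives by (D2) an algebra homomorphism $\A\to\A\otimes\A$. It preserves the three gradings, and it is coassociative and counital because $\sU$ is a group. So the graded dual $\A^*$ is a connected, supercocommutative Hopf superalgebra.

\begin{de}
$\N$ is the Lie superalgebra of primitive elements of $\A^*$.
\end{de}

\begin{nprop}
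We have $\A^*=\cU(\N)$ and $\sch\cU(\N)=\GK$. The part of $\N$ with $p=0$ lies in degree $r=0$ and is isomorphic to $\n$.
\end{nprop}

\begin{proof}
In characteristic zero, a connected graded cocommutative Hopf algebra is the enveloping algebra of its primitive elements (the Milnor-Moore theorem; see \cite[Appendix B]{qu}). We apply this with the degree $p+r+2\hgt\gamma$, and obtain the first sentence.

The bundle $\E^0=\O(-D)$ is the canonical bundle of $Z^\circ$, by (\ref{KD}) below. The map $\theta:Z^\circ\to\sU\cap X_w$ is projective and birational, with affine target. So $\sE_w^{0,r}=0$ for $r>0$ by Grauert-Riemenschneider vanishing, and then $\A^{0,r}=0$ for $r>0$. By Lemma \ref{support}(1), $\A^{0,0}$ has the same character $\mathfrak D^{-1}$ as $\cU(\n)$.

The matrix coefficients of \S\ref{dualU} give a map of Hopf algebras $\cU(\n)^*\to\A^{0,0}$. It is injective. Indeed, let $f_i$ be the Chevalley generators of $\n$. A functional which vanishes on all products $\exp(z_1f_{j_1})\cdots\exp(z_kf_{j_k})$ vanishes on all monomials in the $f_i$. The map is therefore an isomorphism, and we pass to primitive elements in the duals.
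\end{proof}

\section{A Vanishing Theorem}\label{sec-van}

\spoint\label{van} We keep the notation of \S\ref{BS}. The goal of this section is the following.

\begin{nthm}
If \emph{(\ref{H})} holds, then $H^r(Z^\circ,\E^p)=0$ for all $w$, all $p$ and all $r>0$.
\end{nthm}

We filter $\E^p$ by line bundles. Most of them are globally generated, and we transform the others into globally generated ones without changing their cohomology. The hypothesis (\ref{H}) is used only in \S\ref{game}.

\tpoint{Line bundles}\label{lines} For $1\leq j\leq n$, let $j^-$ and $j^+$ be the previous and the next position of the word carrying the letter $i_j$. We set $j^+=\infty$ if there is no next position, and we call $j$ \emph{inner} if $j^+\leq n$. Write line bundles additively. Put $H_j=\theta_j^*\cL(\omega_{i_j})$, with $H_{j^-}=0$ if $j^-$ does not exist.

The bundle $\theta_k^*\cL(\omega_i)$ equals $H_j$, where $j\leq k$ is the last position with letter $i$, and it is trivial if there is no such position. In particular $H_j$ is trivial on $Z^\circ$ unless $j$ is inner.

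The relative cotangent bundle of the $k$-th step of the tower is $\theta_k^*\cL(-\alpha_{i_k})$. Also
\[ D_k=\theta_k^*\cL(\omega_{i_k})-\theta_{k-1}^*\cL(s_{i_k}\omega_{i_k}). \]
Indeed, in the two-dimensional $\sP_{i_k}$-module with highest vector $v$ of weight $\omega_{i_k}$, the class of $g_kv$ modulo $\C v$ vanishes exactly on $D_k$, to first order. Now $\alpha_i=2\omega_i-\sum_{l\neq i}n_{li}\omega_l$ up to a character of $\mathsf G$. Hence
\begin{equation}\label{Dk}
D_k=H_k+H_{k^-}-\sum_{j:\ j<k<j^+}n_{i_ji_k}H_j .
\end{equation}

The tower gives a filtration of $\Omega^1_Z(\log D)$ with quotients
\[ \theta_k^*\cL(-\alpha_{i_k})+D_k=H_{k^-}-H_k\qquad(1\leq k\leq n). \]
In the sum of these classes the inner $H_j$ cancel. So
\begin{equation}\label{KD}
K_Z+D=0\quad\text{on }Z^\circ .
\end{equation}
Moreover $\E^p$ has a filtration with quotients
\[ L_\epsilon=-D+\sum_k\epsilon_k(H_{k^-}-H_k),\qquad\epsilon\in\{0,1\}^n,\quad\textstyle\sum_k\epsilon_k=p . \]

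For inner $j$ put
\[ N(j)=\{k\mid j<k<j^+,\ n_{i_ji_k}\neq0\},\qquad\delta_j=\epsilon_{j^+}-\epsilon_j . \]
The set $N(j)$ is nonempty because the word is reduced. By (\ref{Dk}), on $Z^\circ$ we have
\begin{equation}\label{cj}
L_\epsilon=\sum_{j\text{ inner}}c_jH_j,\qquad c_j=-2+\delta_j+\sum_{k\in N(j)}n_{i_ji_k}.
\end{equation}

\spoint\label{moves} Part (2) of the next lemma is the device of Demazure's proof of Bott's theorem \cite{dem}.

\begin{nlem}
Let $L=\sum_{j\text{ inner}}c_jH_j$, with arbitrary integers $c_j$.
\begin{enumerate}
\item If all $c_j\geq0$, then $H^r(Z^\circ,L)=0$ for $r>0$.
\item If $N(j)=\{k\}$ and $c_j=-1$, then $H^r(Z^\circ,L)\cong H^r(Z^\circ,L-D_k)$ for all $r$.
\end{enumerate}
\end{nlem}

\begin{proof}
(1) For regular dominant $\nu$, the extremal coordinate of weight $w\nu$ is a regular function on $\sU\cap X_w$ which vanishes exactly on the boundary. Its pullback to $Z^\circ$ has divisor $\sum b_kD_k$ with all $b_k>0$. For small rational $\varepsilon>0$, the divisor $\Delta=\sum(1-\varepsilon b_k)D_k$ has coefficients in $[0,1)$. By (\ref{KD}), $K_Z+\Delta$ is $\mathbb Q$-linearly trivial on $Z^\circ$.

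As $L$ is globally generated, $L-(K_Z+\Delta)$ is nef relative to the projective birational map $\theta:Z^\circ\to\sU\cap X_w$. The relative Kawamata-Viehweg theorem \cite[Theorem 1-2-3]{kmm} gives $R^r\theta_*L=0$ for $r>0$. The target is affine, so (1) follows.

(2) It suffices to show that $L$ has no cohomology on $D_k\cap Z^\circ$. The divisor $D_k$ is the Bott-Samelson variety of the word with its $k$-th letter deleted. Put $i=i_j$. Every remaining letter $l$ between the positions $j$ and $j^+$ has $n_{il}=0$. For such $l$, the subgroups $SL_2$ attached to $i$ and $l$ commute, and
\[ \sP_i\times^\sB\sP_l\cong\sP_i\sP_l=\sP_l\sP_i\cong\sP_l\times^\sB\sP_i . \]
So we may move the factor at position $j$ next to the factor at position $j^+$, and then multiply the two. This exhibits $D_k$ as a $\mathbb P^1$-bundle over the Bott-Samelson variety of the word with positions $j$ and $k$ deleted. The map $\theta|_{D_k}$ factors through this bundle.

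For $j\leq m<j^+$, the map $\theta_m$ sends a fibre isomorphically onto a translate of $\sP_i/\sB$. For the other $m$ it is constant on the fibres. So $H_m$ has degree $1$ on the fibres if $m=j$, and degree $0$ otherwise. Thus $L$ has degree $-1$ on the fibres, and all its direct images vanish.
\end{proof}

\tpoint{A combinatorial lemma}\label{game} Call an inner position $j$ \emph{thin} if $|N(j)|=1$, and \emph{thick} otherwise. Suppose that $N(j)=\{k\}$ and that the coefficient of $H_j$ in $L$ is $-1$. To \emph{fire} $j$ is to replace $L$ by $L-D_k$. By Lemma \ref{moves}, Theorem \ref{van} is a consequence of the following statement.

\begin{nlem}
Assume \emph{(\ref{H})}. For every $\epsilon$, a sequence of firings transforms $L_\epsilon$ into a bundle whose inner coefficients are all nonnegative.
\end{nlem}

\begin{proof}
Throughout, $c_j$ denotes the initial coefficient (\ref{cj}). The hypothesis says that every nonzero $n_{il}$ is at least $2$, and that $n_{il}=2$ implies $n_{li}\geq3$. Since $\epsilon$ takes the values $0$ and $1$, we have:
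\begin{itemize}
\item[($**$)] along a sequence $j,j^+,j^{++},\dots$, the nonzero values of $\delta$ alternate in sign.
\end{itemize}

\emph{Step 1: Chains.} Let $N(j)=\{k\}$. Call $k$ the right neighbour of $j$, and call $k^-$, if it exists, the left neighbour. By (\ref{Dk}), firing $j$ lowers the coefficients of its neighbours by $1$. It raises by at least $2$ the coefficient of each inner $l$ with $k\in N(l)$, including $j$ itself. It changes no other inner coefficient.

Since $k^\pm\notin N(j)$, we have $k^-<j<k<j^+<k^+$. Hence $j\in N(k^-)$ if $k^-$ exists, and $j^+\in N(k)$ if $k$ is inner. So if the right neighbour of $j$ is thin, its neighbours are $j$ and $j^+$. If the left neighbour of $j$ is thin, its right neighbour is $j$.

The thin positions are therefore partitioned into maximal \emph{chains} of successive neighbours. Two letters alternate along a chain, and the position two steps to the right of $j$ is $j^+$.

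Suppose that $N(j)=N(j')=\{k\}$ with $j\neq j'$. By the above, neither $k$ nor $k^-$ is thin, so $\{j\}$ and $\{j'\}$ are chains of length one. This is the only case in which a firing in one chain affects another chain, and the effect is then to raise a coefficient.

\emph{Step 2: Firing inside a chain.} Let $N(j)=\{k\}$. Then $c_j<0$ exactly when $n_{i_ji_k}=2$ and $\delta_j=-1$, and in that case $c_j=-1$. Consider a chain which contains such a $j$. Call its letters $\mathrm A=i_j$ and $\mathrm B=i_k$, so that $n_{\mathrm{AB}}=2$ and $n_{\mathrm{BA}}\geq3$. The members with letter $\mathrm A$ have $c=\delta$. Those with letter $\mathrm B$ have $c\geq1+\delta\geq0$. From ($**$) we draw two conclusions.
\begin{itemize}
\item[(a)] Two consecutive $\mathrm B$-members cannot both have $c=0$.
\item[(b)] Between two negative members there are at least two positive ones. Indeed, there is an $\mathrm A$-member with $c=1$ between them, and by (a) one of its neighbours is positive.
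\end{itemize}

For each negative member $j$, let $\Sigma_j$ be the largest interval of the chain which contains $j$ and in which all other members have $c=0$. By (a), $j$ is an end of $\Sigma_j$. By (b), these intervals are disjoint, a member adjacent to one of them is positive, and no member is adjacent to two of them.

Fire the members of $\Sigma_j$ in order, starting with $j$. Each has coefficient $-1$ when its turn comes. It then rises to at least $1$, and is lowered at most once afterwards. A member of the chain outside the intervals is lowered at most once, and only if it is positive. So all members of the chain end with nonnegative coefficients.

Do this in every chain, with one exception. If several negative chains of length one have the same set $N(j)$, fire only one of them; this makes all of them positive. Then each $D_k$ is subtracted at most once, and every thin position ends with a nonnegative coefficient.

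\emph{Step 3: Thick positions.} Let $l$ be thick. Then $c_l\geq2+\delta_l\geq1$, and this coefficient is lowered only when $D_l$ or $D_{l^+}$ is subtracted. So it suffices to show that $D_l$ is not subtracted when $c_l=1$. In that case $\delta_l=-1$, and $n_{i_li_k}=2$ for all $k\in N(l)$.

Suppose that $D_l$ is subtracted, by firing a position $j'$ with $N(j')=\{l\}$. Then $j'$ is the last member of its chain. Since $j'^+\in N(l)$, we have $n_{i_li_{j'}}=2$. So in this chain $i_l=\mathrm A$ and $i_{j'}=\mathrm B$. As $j'$ was fired, it lies in $\Sigma_j$ for some negative $j<j'$. The values of $\delta$ along $j,j^+,\dots,l$ are then $-1,0,\dots,0,-1$. This contradicts ($**$).
\end{proof}

\section{Proof of Main Theorem}\label{sec-pf}

\spoint\label{main} Recall that the integers $m(\gamma,p)$ are defined by (\ref{prod}).

\begin{nthm}
\emph{(1)} For every generalized Cartan matrix, $m(\gamma,p)=\sum_r(-1)^{p+r}\dim\N^{p,r}_\gamma$. The formula \emph{(\ref{cs-intro})} holds for every dominant $\lambda$.

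\emph{(2)} Assume \emph{(\ref{H})}. Then:
\begin{enumerate}
\item[(a)] $\N^{p,r}=0$ for $r>0$;
\item[(b)] $\N$ is generated by elements $f_i\in\N^{0,0}_{\alpha_i}$ and $\bar f_i\in\N^{1,0}_{\alpha_i}$;
\item[(c)] $m_\gamma(-t)\in(1+t)^2\,\Z_{\geq0}[t]$ for every $\gamma\in R^+_{im}$.
\end{enumerate}
\end{nthm}

\tpoint{Proof of (1)} By the Poincar\'e-Birkhoff-Witt theorem, $\sch\cU(\N)$ is a product over a homogeneous basis of $\N$. A basis vector in $\N_\gamma^{p,r}$ contributes $(1-t^pe^{-\gamma})^{-1}$ if it is even, and $1-t^pe^{-\gamma}$ if it is odd. By Proposition \ref{defN}, this product is (\ref{prod}). This gives the formula for $m(\gamma,p)$.

Now substitute (\ref{prod}) in Proposition \ref{sym}. By Lemma \ref{support}, the factors with $p=0$ cancel $\mathfrak D$, and the remaining factors are those of (\ref{cs-intro}). \qed

\tpoint{Proof of (2a) and (2b)} By Theorem \ref{van} and induction on $n$, the sequence (\ref{les}) reduces to
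\begin{equation}\label{ses}
0\to\bigoplus_{\ell(w)=n}\Gamma(Z^\circ_w,\E^\bullet)\to\sH(\sU_n)\to\sH(\sU_{n-1})\to0,
\end{equation}
with all terms in degree $r=0$. This proves (a).

By the last clause of (D3), it also shows that pullback embeds $\sH(\sU_n)$ in $\bigoplus_{\ell(w)\leq n}\Omega^\bullet(Z^\circ_w)$. A form on $Z^\circ_w$ is determined by its restriction to the chart in which every position is a fold. On that chart, $\theta$ is the product map of the root subgroups $x_{-\alpha_{i_k}}(\C)$.

Dually, $\cU(\N)$ is spanned by products of elements in the images of the Hopf algebras $\Omega^\bullet(x_{-\alpha_i}(\C))^*$. Each of these is $\C[f_i]\otimes\bigwedge(\bar f_i)$, with $f_i$ and $\bar f_i$ primitive. So the Lie subalgebra generated by the $f_i$ and $\bar f_i$ has the same enveloping algebra as $\N$, and hence equals $\N$. \qed

\tpoint{Proof of (2c)} An imaginary root $\gamma$ is not proportional to a real root, and the real roots are countable. So we can choose $h\in\operatorname{Lie}\sT$ with $\gamma(h)=0$ and $\beta(h)\neq0$ for every real root $\beta$. Choose also $h'$ with $\gamma(h')=-1$.

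We first show that $(\A_\gamma,\iota_h)$ is acyclic. In the chart $Z_\sigma$, the vector field of $h$ is
\[ -\sum_k\beta_k(h)\,z_k\,\partial/\partial z_k . \]
Regard it as a section of $T_Z(-\log D)$. It has no zero in $Z_\sigma$ if $\sigma$ has a fold, and otherwise its only zero is the origin. That point lies over $w\sB$, so it is not in $Z^\circ_w$ when $w\neq1$.

For $w\neq1$, the complex $(\E^\bullet,\iota_h)$ on $Z_w^\circ$ is thus a twist of the Koszul complex of a nowhere vanishing section, and so it is exact. Its terms have no higher cohomology, by Theorem \ref{van}. Hence its complex of global sections is exact. Now (\ref{ses}) is an exact sequence of complexes for $\iota_h$, and $\sH(\sU_0)_\gamma=0$. The acyclicity of $\A_\gamma$ follows by induction on $n$.

The operator $\iota_h$ is a derivation of $\A$. It is also a coderivation, since the multiplication of $\sU$ is $\sT$-equivariant. So its transpose is a derivation of $\cU(\N)$ which preserves $\N$. The symmetrization isomorphism $\operatorname{Sym}(\N)\to\cU(\N)$ commutes with this derivation. Hence $\N_\gamma$ is a direct summand of the complex $\cU(\N)_\gamma$, and it is acyclic.

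Let $V$ be the dual of $\N_\gamma$. It is the part of weight $\gamma$ of $\A_+/\A_+^2$, where $\A_+$ is the augmentation ideal. The derivations $d,\iota_h,\iota_{h'}$ act on $V$. They satisfy Cartan's relations, because $\A_\gamma$ embeds in the forms on a smooth variety. Thus the contractions anticommute and have square zero, and
\[ d\iota_h+\iota_hd=0,\qquad d\iota_{h'}+\iota_{h'}d=1\qquad\text{on }V. \]
Put $V'=\ker\iota_{h'}$. The second relation shows that $V=V'\oplus dV'$ and that $d$ is injective on $V'$. Both summands are stable under $\iota_h$, so $(V',\iota_h)$ is acyclic. With $V''=\ker\iota_h\cap\ker\iota_{h'}$, we conclude that
\[ m_\gamma(-t)=\sum_p\dim V^p\,t^p=(1+t)\sum_p\dim V'^{\,p}\,t^p=(1+t)^2\sum_p\dim V''^{\,p}\,t^p . \]
This completes the proof of Theorem \ref{main}. \qed

\tpoint{Rank two}\label{rank2} We prove the corollary stated in the introduction. A matrix of rank two is hyperbolic when $n_{12}n_{21}>4$. If neither entry is $1$, then (\ref{H}) holds, and Theorem \ref{main}(2c) applies.

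Suppose that $n_{21}=1$ and $n_{12}\geq5$. Then $\gamma=2\alpha_1+\alpha_2$ is an imaginary root. The positive roots below it are $\alpha_1$, $\alpha_2$ and $\alpha_1+\alpha_2$, all of them real. An imaginary root is never a sum of elements of a single set $S_y$, since it remains positive under $y^{-1}$. So by (\ref{macid}), the coefficient of $e^{-\gamma}$ in $\GK^{-1}$ is zero.

On the other hand, by (\ref{prod}) this coefficient is the coefficient of $x^2$ in
\[ -\frac{1-x}{1-tx}\Big((1-t)(1+x)+m_\gamma(t)\,x^2\Big), \]
which is $(1-t)^2(1+t)-m_\gamma(t)$. Hence $m_\gamma(t)/(1-t)^2=1+t$, whose coefficients do not alternate. \qed

\tpoint{Remarks} (i) In the simply-laced untwisted affine case, the constant term identity gives $m_\gamma(t)=(1-t)\sum_i(1-t^{e_i})$ for every $\gamma\in R^+_{im}$, where the $e_i$ are the exponents of the finite root system; see \cite[\S4]{mpw}. Then (\ref{cs-intro}) is the theorem of \cite{pat}, with the correction factor\footnote{The 2014 preprint of \cite{pat} displays the reciprocal of this product. In type $A_1^{(1)}$, the form given here can be checked on the coefficient of $e^{-\alpha_1-\alpha_2}$ in $\sum_wT_w(1)$, which is $-2t(1-t)$.}
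\[ \prod_{\gamma\in R^+_{im}}\prod_i\frac{1-q^{-e_i}e^{-\gamma}}{1-q^{-e_i-1}e^{-\gamma}} . \]
For the minimal imaginary root, the degree of $m_\gamma$ is the Coxeter number, which equals $\hgt\gamma$. So the bound in Lemma \ref{support}(3) is attained.

(ii) Some hypothesis is needed for Theorem \ref{van}. In type $A_2^{(1)}$ we have $m_\gamma(t)=2-3t+t^3$, so $\N_\gamma^{3,r}\neq0$ for some odd $r$. We do not know whether the vanishing persists when pairs with $n_{ij}=n_{ji}=2$ are allowed.

\end{document}
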